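\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks,final]{hyperref}

\newtheorem*{itheorem}{Main theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Jord}{Jord}
\DeclareMathOperator{\SJord}{SJord}
\DeclareMathOperator{\TAG}{TAG}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ev}{ev}

\newcommand{\kk}{\Bbbk}
\newcommand{\SJ}{\mathit{SJ}}
\newcommand{\TKK}{\mathfrak{T}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calR}{\mathcal{R}}
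\newcommand{\calS}{\mathcal{S}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bc}{\mathbf{c}}

\begin{document}

\title{The growth of free Jordan algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The dimensions of free Jordan algebras on three or more generators are unknown, and the formula for them conjectured by Kashuba and Mathieu has turned out to be false. We determine these dimensions asymptotically in characteristic zero. The component of degree $n$ of the free Jordan algebra on $D$ generators has dimension $\frac12(D^n+D^{\lceil n/2\rceil})$, up to an error bounded by a polynomial in $n$. The $n$-th component of the Jordan operad has dimension $n!\,(\frac12+O(\varepsilon^n))$ for every $\varepsilon>0$. Both results come from a quantitative form of a structure theorem: a finitely generated free Jordan algebra is a subdirect product of the free special Jordan algebra and a Jordan PI-algebra.
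\end{abstract}

\maketitle

\section{Introduction}

For associative, commutative and Lie algebras, the size of a free algebra is given by a short formula. No such formula is available for Jordan algebras. The purpose of this paper is to show that a short formula does hold for them up to a very small error.

The formula comes from an old comparison. Let $\Jord(V)$ be the free non-unital Jordan algebra on a vector space $V$ of dimension $D$ over a field $\kk$ of characteristic zero. Let $H(V)$ be the space of elements of the free associative algebra on $V$ that are fixed by the reversal of words. There is a canonical map $\Jord(V)\to H(V)$, whose image is the free special Jordan algebra $\SJord(V)$. By theorems of Shirshov and Cohn \cite{Shirshov,Cohn}, this map is bijective in positive degrees for $D\le2$. For $D\ge4$ it has a cokernel, since the tetrad $x_1x_2x_3x_4+x_4x_3x_2x_1$ is not a Jordan element. For $D\ge3$ it has a kernel, the ideal of special identities, whose first elements were found by Glennie \cite{Glennie}. This kernel is the main difficulty: by definition, it cannot be seen in any associative algebra.

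Kashuba and Mathieu \cite{KM} proposed to bypass it by homological algebra. They identified the Tits--Allison--Gao construction of $\Jord(V)$ with a free Lie algebra in the category $\TKK$ of sums of trivial and adjoint $\mathfrak{sl}_2$-modules, and conjectured a vanishing of homology that would determine the character of $\Jord(V)$. Dotsenko and Kashuba \cite{DK} proved the associative analogue of that conjecture and disproved the commutative one. They also showed that the map from the free Lie algebra in $\TKK$ to the free associative algebra in $\TKK$ retains exactly $\SJord(V)$, so that special identities measure the failure of the Poincar\'e--Birkhoff--Witt theorem in $\TKK$. The conjecture itself was then disproved by Dotsenko and Hentzel \cite{DH}, who also computed the multilinear components $\Jord(n)$ for $n\le10$; for example, $\dim\Jord(10)=1785840$, while $10!/2=1814400$. Mashurov and Sartayev \cite{MS} computed $\SJord(n)$ for $n\le12$. We are not aware of an earlier determination of even the exponential rate of growth of $\Jord(V)$ for any $D\ge3$.

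We prove that both the kernel and the cokernel of the canonical map are negligible.

\begin{itheorem}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\dim V=D$ is finite, the kernel and the cokernel of $\Jord(V)\to H(V)$ have polynomial growth. Hence there is a constant $c=c(D)$ such that
 \[
\dim\Jord(V)_n=\frac{D^n+D^{\lceil n/2\rceil}}{2}+O(n^c).
 \]
\item For every $\varepsilon>0$, the kernel and the cokernel of the map of multilinear components $\Jord(n)\to H(n)$ have dimension $O(\varepsilon^n n!)$. Hence
 \[
\dim\Jord(n)=n!\left(\frac12+O(\varepsilon^n)\right),
 \]
that is, the series $\sum_n\dim\Jord(n)\,\zeta^n/n!$ differs from $\frac{1}{2(1-\zeta)}$ by an entire function.
\item If $\dim V$ is finite, $\Jord(V)$ is a subdirect product of $\SJord(V)$ and a Jordan PI-algebra.
\end{enumerate}
\end{itheorem}

As consequences, we find the asymptotic decomposition of $\Jord(n)$ into irreducible modules, and show that the Poincar\'e--Birkhoff--Witt map of \cite{DK} has a negligible kernel. We do not obtain an exact formula for the error terms.

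The central result is Theorem \ref{th:intersection}. It gives an ideal of the multiplication envelope, defined by identities that do not depend on $D$, whose power of exponent $256D$ contains no nonzero special identities. The linearity of this exponent in $D$ is what makes (ii) accessible. Several ideas in the proof have earlier sources. Tetrad-eating ideals are due to Zelmanov \cite{Zelmanov,MZ}. So is the device of choosing a Peirce index that the arguments of a special identity do not use; see \cite{SZ} for a recent instance. Our count of words adapts Razmyslov's proof that complexity functions of proper varieties of Lie algebras are entire \cite{Razmyslov}, and our use of powers of ideals in a free algebra is modelled on the work of Cuntz and Quillen on excision \cite{CQ}. The earlier work closest to (iii) is that of Medvedev on finitely generated Jordan PI-algebras \cite{Med1}, which we use, and on radicals of finitely generated free Jordan algebras \cite{Med2}.

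\section{Conventions and recollections}

The field $\kk$ has characteristic zero. Jordan and associative algebras are unital unless stated otherwise. The Jordan product is written $a\circ b$, and juxtaposition is reserved for associative products and actions. A product of subspaces always means the linear span of the products. We fix a countable set of variables $X=\{x_1,x_2,\ldots\}$, and use a set in place of the vector space that it spans whenever this is convenient.

\subsection{Free algebras and their identities}

Let $J(V)=\kk\oplus\Jord(V)$ be the free unital Jordan algebra and $A(V)$ the free associative algebra on $V$. Let $*$ be the anti-involution of $A(V)$ fixing $V$, so that $H(V)$ is its space of invariants. We denote the canonical map $J(V)\to H(V)$ by $a\mapsto\bar a$, its image by $\SJ(V)$, and its kernel by $S(V)$.

All functors $N$ of $V$ that we consider have the form $N(V)=\bigoplus_n N(n)\otimes_{\mathfrak{S}_n}V^{\otimes n}$, where $N(n)$ is the multilinear component. We put
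 \[
f_N(\zeta)=\sum_{n\ge0}\dim N(n)\frac{\zeta^n}{n!},
 \]
and write $\ll$ for the coefficientwise inequality of series. A graded vector space has \emph{polynomial growth} if the dimension of its component of degree $n$ is bounded by a polynomial in $n$.

A \emph{T-ideal} is an ideal $T$ of $J(X)$ that is stable under all endomorphisms, and $T(V)\subset J(V)$ is the ideal of its values. We call $T$ \emph{essential} if $T\not\subset S(X)$. A \emph{Jordan PI-algebra} is a Jordan algebra satisfying an identity that does not belong to $S(X)$. The cube $I^3=(I\circ I)\circ I$ of an ideal of a Jordan algebra is an ideal \cite{ZSSS}. Since $A(X)$ is a domain and $\bar a\bar b\bar a$ is a Jordan polynomial in $\bar a$ and $\bar b$, cubes and finite intersections of essential T-ideals are essential.

\subsection{Multiplication envelopes}\label{sec:envelopes}

The multiplication envelope of a Jordan algebra $J$ is the associative algebra generated by symbols $L_a$, linear in $a\in J$, subject to $L_1=1$ and
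\begin{gather}
[L_{a\circ b},L_c]+[L_{b\circ c},L_a]+[L_{c\circ a},L_b]=0,\label{eq:cyclic}\\
L_aL_bL_c+L_cL_bL_a+L_{(a\circ c)\circ b}-L_{a\circ b}L_c-L_{b\circ c}L_a-L_{c\circ a}L_b=0,\label{eq:cubic}
\end{gather}
see \cite[Ch.~II]{Jacobson}. It acts on $J$, and it has an anti-involution fixing all $L_a$. The element $[L_a,L_b]$ acts on $J$ by a derivation $\partial_{a,b}$, and
\begin{equation}\label{eq:derivation}
[[L_a,L_b],L_c]=L_{\partial_{a,b}(c)}.
\end{equation}

Let $U(V)$ be the multiplication envelope of $J(V)$. By \eqref{eq:cubic}, it is generated by the elements $L_x$ and $L_{x\circ y}$ with $x,y\in V$. If $z$ is a new variable, the map $u\mapsto uz$ identifies $U(V)$ with the part of $J(V\oplus\kk z)$ that is linear in $z$. Likewise, $u\otimes v\mapsto uzv^*$ identifies the algebra $B(V)=A(V)\otimes A(V)$ with the part of $A(V\oplus\kk z)$ that is linear in $z$. The canonical map then becomes the homomorphism
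 \[
\pi\colon U(V)\to B(V),\qquad \pi(L_a)=\tfrac12(\bar a\otimes1+1\otimes\bar a).
 \]
Its image lies in the subalgebra $\Gamma(V)$ of symmetric tensors, and we denote its kernel by $K(V)$. We omit $V$ from the notation when no confusion can arise. By construction,
\begin{equation}\label{eq:shift}
K(n)\cong S(n+1),\qquad (\Gamma/\pi(U))(n)\cong(H/\SJ)(n+1).
\end{equation}

Suppose that $V$ has a basis $x_1,\ldots,x_D$. The $i$-th \emph{derivative} of an element of $J(V)$ or $A(V)$ is the part linear in $z$ of the result of the substitution $x_i\mapsto x_i+z$; it belongs to $U$ or $B$ respectively. If $f$ is homogeneous of degree $n$, then substituting $x_i$ for $z$ in its $i$-th derivative and summing over $i$ gives $nf$. For $n>0$, the derivatives therefore give embeddings
\begin{equation}\label{eq:Euler}
S(V)_n\hookrightarrow K_{n-1}^{\oplus D},\qquad (H(V)/\SJ(V))_n\hookrightarrow(\Gamma/\pi(U))_{n-1}^{\oplus D}.
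\end{equation}

For a T-ideal $T$, let $P_T$ be the ideal of $U(V)$ generated by all $L_t$ with $t\in T(V)$. The quotient $U/P_T$ is the multiplication envelope of $J(V)/T(V)$.

We need the following version of a standard observation.

\begin{proposition}\label{prop:two}
Let $\ell_a$, for $a\in J$, be operators on a vector space that are linear in $a$ and satisfy $\ell_1=1$ and \eqref{eq:derivation}. Let $\calL$ be their span, and let $\calC$ be the span of the left-hand sides of \eqref{eq:cubic} for these operators. If a subspace $W$ is stable under all $[\ell_a,\ell_b]$, then $\calL^3W\subset\calL^2W+\calC W$.
\end{proposition}

\begin{proof}
Let $w\in W$. By the assumptions, $\ell_a[\ell_b,\ell_c]w$ and $[\ell_a,\ell_b]\ell_cw$ belong to $\calL W$. Thus $\ell_a\ell_b\ell_cw$ is symmetric in $a,b,c$ modulo $\calL W$, and the left-hand side of \eqref{eq:cubic} sends $w$ to $2\ell_a\ell_b\ell_cw$ modulo $\calL^2W$.
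\end{proof}

In particular, the T-ideal generated by a multilinear polynomial $g$ is spanned by the values of $y\circ(y'\circ g)$, where $y,y'$ are new variables.

\subsection{Some known theorems on Jordan algebras}

We shall use the following four results.

\begin{itemize}
\item \emph{Macdonald's theorem} \cite[Ch.~I]{Jacobson}. An element of $S(X)$ that involves at most three variables and is linear in one of them is zero.
\item \emph{The Peirce decomposition} \cite[Ch.~III]{Jacobson}. If $e$ is an idempotent of a Jordan algebra $\calJ$, then $\calJ=\calJ_1\oplus\calJ_{1/2}\oplus\calJ_0$, where $\calJ_i$ is the eigenspace of $L_e$ with eigenvalue $i$. The subspace $\calJ_1$ is a subalgebra, $\calJ_1\circ\calJ_0=0$, and $v\mapsto2L_v$ is a homomorphism from $\calJ_1$ to the special Jordan algebra $\End(\calJ_{1/2})$.
\item \emph{Zelmanov's theorem} \cite{Zelmanov}, see also \cite{MZ}. The algebra $\SJ(X)$ has a nonzero ideal all of whose elements $t$ \emph{eat tetrads}: $tabc+cbat\in\SJ(X)$ for all $a,b,c\in\SJ(X)$.
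\item \emph{Medvedev's theorem} \cite{Med1}. The multiplication envelope of a finitely generated Jordan PI-algebra is an associative PI-algebra.
\end{itemize}

By Shirshov's height theorem \cite{ZSSS}, finitely generated associative PI-algebras have polynomial growth. So Medvedev's theorem implies that $U(V)/P_T$ has polynomial growth whenever $T$ is essential and $\dim V$ is finite.

\section{Jordan PI-algebras}

In this section, we shall bound the size of the algebras $U/P_T^N$ for an essential T-ideal $T$. In Razmyslov's argument for Lie algebras, every word that begins with its largest letter is the leading term of a Lie element. We begin by showing that the corresponding statement for $U$ has few exceptions.

A \emph{letter} is a symbol $L_{x_i}$, or a symbol $L_{x_i\circ x_j}$ with $i>j$. We order letters lexicographically by the pairs $(i,0)$ and $(i,j)$ respectively. A \emph{word} is a sequence of letters in which no variable is repeated; words span the multilinear components of $U$. Words are only compared when they have the same set of variables, and then they are compared lexicographically. This order is compatible with concatenation.

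\begin{definition}
A \emph{block} is a nonempty word whose largest variable occurs in its first letter. A block is \emph{good} if it is equal in $U$ to the sum of an element $L_a$, with $a\in J(X)$, and a linear combination of smaller words. Otherwise it is \emph{bad}.
\end{definition}

Every letter is a good block, and every nonempty prefix of a block is a block. Let $b_n$ be the number of bad blocks in the variables $x_1,\ldots,x_n$.

\begin{proposition}\label{prop:bad}
The function $b(\zeta)=\sum_n b_n\zeta^n/n!$ is entire.
\end{proposition}

\begin{proof}
Let $n\ge2$. Put $J'=\Jord(x_1,\ldots,x_{n-1})$, $I=J'\circ J'$ and $U'=U(x_1,\ldots,x_{n-1})$, and let $W=U'x_n$ be the space of Jordan polynomials in $x_1,\ldots,x_n$ that are linear in $x_n$. We work in $U(n)$, and write $\equiv$ for congruence modulo $L_W+L_{J'}U$. The multilinear part of $L_{J'}U$ is spanned by the words that are not blocks, and these are smaller than all blocks. Consequently, bad blocks are linearly independent in the quotient, for the largest block in a dependence would be good. It suffices to bound the dimension of this quotient.

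The quotient is spanned by the elements $L_au$ with $a\in W$ and $u\in U'$. For $b,c\in J'$, formula \eqref{eq:derivation} gives $L_aL_bL_cu\equiv L_{\partial_{a,b}(c)}u$, so it is in fact spanned by the elements $L_aL_b$. Relation \eqref{eq:cubic} for the triple $(b,a,c)$ gives
 \[
L_{a\circ b}L_c+L_{a\circ c}L_b\equiv0,
 \]
and then \eqref{eq:cyclic} gives $L_aL_{b\circ c}\equiv0$. For $b\in I$, it follows that $L_{a\circ b}L_c\equiv-L_{a\circ c}L_b\equiv0$. Thus the quotient is spanned by the elements $L_{ux_n}L_{x_i}$ with $i<n$, and such an element depends only on the class of $u$ in $U'/L_IU'$.

By \eqref{eq:cubic}, we have $L_bL_cL_d+L_dL_cL_b\in L_IU'$ for all $b,c,d\in J'$. Taking $d\in I$, we see that $L_IU'$ is stable under left multiplication by $L_bL_c$. Therefore, modulo $L_IU'$, a word vanishes if it has a letter with two variables in an odd position, and words are skew-symmetric in the letters in odd positions. A word in $p$ variables whose letters in odd positions have one variable each has at least $p/3$ such letters. There are at most $2^p$ ways to prescribe the sizes of the letters, so the multilinear part of $U'/L_IU'$ in $p$ given variables has dimension at most $2^pp!/\lceil p/3\rceil!$. With $p=n-2$, we obtain
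 \[
b_n\le\frac{2^{n-2}(n-1)!}{\lceil(n-2)/3\rceil!},
 \]
and the assertion follows.
\end{proof}

\begin{proposition}\label{prop:entire}
If $T$ is essential, the function $f_{U/P_T}$ is entire.
\end{proposition}

\begin{proof}
Since $U(x_1,x_2)/P_T$ has polynomial growth, the $2^m$ products of length $m$ of the elements $L_{x_1}$ and $L_{x_2}$ are linearly dependent in it for some $m$. Linearizing a dependence, we get a relation
\begin{equation}\label{eq:weak}
L_{a_1}\cdots L_{a_m}=\sum_{1\ne\sigma\in\mathfrak{S}_m}\alpha_\sigma L_{a_{\sigma(1)}}\cdots L_{a_{\sigma(m)}}
\end{equation}
that holds in $U(X)/P_T$ for all $a_i\in J(X)$.

Call a \emph{$k$-chain} a concatenation $w_1\cdots w_k$ of good blocks whose largest variables decrease. Suppose that $w_1\cdots w_m$ is an $m$-chain, and choose $a_i$ so that $L_{a_i}$ is $w_i$ plus smaller words. The left-hand side of \eqref{eq:weak} is $w_1\cdots w_m$ plus smaller words. The right-hand side is a combination of words $v_{\sigma(1)}\cdots v_{\sigma(m)}$ with $v_j\le w_j$, and each of them is smaller than $w_1\cdots w_m$. Indeed, let $i$ be the first index moved by $\sigma$. Either $v_j<w_j$ for some $j<i$, or the comparison is decided by the first letter of $v_{\sigma(i)}$, which is smaller than the first letter of $w_i$. Hence the words that have no $m$-chain as a subword span the multilinear components of $U/P_T$.

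Let $q_k(\zeta)$ be the exponential generating function of words without $k$-chains. We show by induction that $q_k$ is entire, starting from $q_1=1$. Write a nonempty word without $k$-chains as $wv$, where $v$ begins with the letter containing the largest variable, and split $v=v'v''$ as follows. If $v$ is bad, let $v'=v$. Otherwise, let $v'$ be the shortest nonempty prefix of $v$ such that it and all longer prefixes are good. Then $v'$ is a letter, a bad block, or a bad block followed by a letter. The generating function $\beta$ of such blocks satisfies $\beta\ll b+(1+b)(\zeta+\zeta^2/2)$, so it is entire by Proposition \ref{prop:bad}.

The word $w$ has no $k$-chains. The word $v''$ has no $(k-1)$-chains, since the part of $v$ preceding such a chain would be a good block completing it to a $k$-chain. As the largest variable belongs to $v'$, we obtain $q_k'\ll q_k\beta'q_{k-1}$. Therefore $q_k\ll\exp\int_0^\zeta\beta'q_{k-1}$, which is entire.
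\end{proof}

\begin{corollary}\label{cor:powers}
Let $T$ be essential. If $\dim V$ is finite, each algebra $U(V)/P_T^N$ has polynomial growth. Moreover, for every $\zeta>0$ there is a constant $C\ge1$ such that $f_{U/P_T^N}(\zeta)\le C^N$ for all $N\ge1$.
\end{corollary}

\begin{proof}
We may assume that $P_T\ne U$. Choose a multigraded complement $R$ of $P_T$ in $U$; it contains $1$. Let $Y$ be the span of the generators $L_x$, $L_{x\circ y}$, and let $W$ be the projection of $RY$ to $P_T$ along $R$. The subspace $R+WU$ contains $1$ and is stable under right multiplication by $Y$, so it equals $U$. Iterating, we get
 \[
U=R+WR+\cdots+W^{N-1}R+P_T^N.
 \]
Since $W$ is a multigraded quotient of $R\otimes Y$, this proves the first assertion. It also gives $f_{U/P_T^N}\ll\sum_{j<N}(\zeta+\zeta^2/2)^jf_{U/P_T}^{\,j+1}$, so the second assertion follows from Proposition \ref{prop:entire}.
\end{proof}

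\section{Special identities and tetrads}

In this section, we shall treat one polynomial at a time. We show that any given special identity is annihilated by an essential T-ideal, and we restate Zelmanov's theorem in the form needed later.

\begin{proposition}\label{prop:annihilator}
For every multilinear $f(y_1,\ldots,y_d)\in S(X)$, there is an essential T-ideal $T$ whose product with the T-ideal generated by $f$ is zero. Consequently, for any finite set of multilinear elements of $K(X)$, there is an essential T-ideal $T$ such that $P_Tk=0$ for all values $k$ of these elements in all algebras $U(V)$.
\end{proposition}

\begin{proof}
The second assertion follows by applying the first one in $J(V\oplus\kk z)$ and taking a finite intersection of T-ideals. The first one will follow from a comparison of dimensions, for which we may assume $\kk$ algebraically closed.

Let $x$ be a new variable. By Macdonald's theorem, $\pi$ identifies $C=U(\kk x)$ with the ring of symmetric polynomials in two variables $s,t$, and $L_{p(x)}=\frac12(p(s)+p(t))$. For a finite nonempty set $Y$ of variables different from $x$, let $M_Y$ be the part of $J(\{x\}\cup Y)$ that is multilinear in $Y$, graded by the degree in $x$. It is a module over the polynomial ring $C_Y=\bigotimes_{y\in Y}C$, where an element $c$ of the factor indexed by $y$ acts by the substitution $y\mapsto cy$.

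We claim that $M_Y$ is finitely generated. For $|Y|=1$ it is free of rank one. For $|Y|=2$, Macdonald's theorem embeds it into the corresponding part of the free associative algebra. That part is the sum of two copies of $\kk[s_0,s_1,s_2]$, where $s_0,s_1,s_2$ record the powers of $x$ before, between and after the two variables. The ring $C_Y$ acts through the symmetric polynomials in $s_0,s_1$ and in $s_1,s_2$, so these modules are Noetherian. For larger $Y$, every monomial is obtained by substituting elements of $M_{Y'}$ and $M_{Y''}$, for some proper decomposition $Y=Y'\sqcup Y''$, into an element of $M_{\{y',y''\}}$. As $M_{Y'}$ and $M_{Y''}$ are stable under multiplication by polynomials in $x$, it is enough to substitute them into finitely many generators of $M_{\{y',y''\}}$. Each substitution map $M_{Y'}\otimes M_{Y''}\to M_Y$ is $C_Y$-linear, and the claim follows by induction.

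Now let $Y=\{y_1,\ldots,y_d\}\sqcup Y'$ for a finite set $Y'$. Let $N$ be the graded submodule of $M_Y$ spanned by the elements $uf(c_1y_1,\ldots,c_dy_d)$, where $c_i\in C$, and $u\in U(\{x\}\cup Y')$ is multilinear in $Y'$. We shall prove that, whatever the size of $Y'$,
\begin{equation}\label{eq:support}
\dim N_{\le n}=O(n^{2d}).
\end{equation}
A maximal ideal $\fm$ of $C_Y$ is given by maximal ideals $\fm_y\subset C$, that is, by unordered pairs of scalars $s_y,t_y$ for $y\in Y$. Let $\Sigma$ be the set of the scalars attached to $y_1,\ldots,y_d$. It suffices to show that $N_\fm=0$ whenever some $b\in Y'$ has $s_b\notin\Sigma$, for then the support of $N$ has dimension at most $2d$.

Fix $j\ge1$, and take the quotient of $J(\{x\}\cup Y)$ by the ideal generated by all the spaces $\fm_y^jy$ and all monomials of degree at least two in some $y\in Y$. This quotient is $\kk[x]\oplus\calJ'$, where
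 \[
\calJ'=\bigoplus_{\varnothing\ne Z\subset Y}M_Z\Big/\sum_{y\in Z}\fm_y^jM_Z
 \]
is a finite-dimensional ideal. The action of $C$ on $\calJ'$ by multiplications has a kernel $\mathfrak a$ of finite codimension. The ideal $\mathfrak a\kk[s,t]$ also has finite codimension, so it contains $h(s)$ and $h(t)$ for a nonzero polynomial $h$, which we may take to vanish at all $s_y,t_y$. The symmetric elements of $\mathfrak a\kk[s,t]$ lie in $\mathfrak a$, so $h\kk[x]$ annihilates $\calJ'$. We obtain a Jordan algebra $\calJ=\kk[x]/(h)\oplus\calJ'$.

Let $e\in\kk[x]/(h)$ be the idempotent equal to $1$ on $\Sigma$ and to $0$ at the other roots of $h$. The only eigenvalue of $L_e$ on $Cy\cong C/\fm_y^j$ is $\frac12(e(s_y)+e(t_y))$. Therefore $Cy_i\subset\calJ_1$ for all $i$, while $e\circ b=\alpha b$ with $\alpha\in\{0,\frac12\}$. Let $\mathcal N$ be the kernel of the homomorphism $\calJ_1\to\End(\calJ_{1/2})$. It is an ideal of $\calJ_1$ annihilated by $\calJ_{1/2}+\calJ_0$, hence an ideal of $\calJ$, and $L_b\mathcal N=0$. Since $f$ is a special identity, $\mathcal N$ contains all $f(c_1y_1,\ldots,c_dy_d)$. For any $v\in\calJ$, relation \eqref{eq:cubic} for the triple $(b,v,e)$ reads $(\alpha-1)L_{b\circ v}=0$ on $\mathcal N$, so $L_{b\circ v}\mathcal N=0$ as well. An element $u$ that is linear in $b$ is a combination of products of generators each of which has a factor $L_b$ or $L_{b\circ v}$. Thus $N$ vanishes in $\calJ$, which implies $N\subset\fm^jM_Y$. As $j$ is arbitrary, Krull's intersection theorem gives $N_\fm=0$, and \eqref{eq:support} is proved.

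Finally, put $m=2d+1$ and $Y'=\{b_1,\ldots,b_m,v_1,v_2,v_3,v_4\}$. The elements
 \[
(L_x^{n_1}b_1)\circ\bigl((L_x^{n_2}b_2)\circ(\cdots\circ(L_x^{n_m}b_m))\bigr),\qquad n_1+\cdots+n_m\le n,
 \]
have linearly independent images in the free associative algebra. Indeed, in the notation used above, the terms in which $b_1,\ldots,b_m$ occur in this order form a nonzero multiple of $\prod_i(s_{i-1}+s_i)^{n_i}$. There are $\binom{n+m}{m}$ such elements. By \eqref{eq:support}, for large $n$ some nontrivial combination $g$ of them satisfies
 \[
(v_1\circ(v_2\circ g))\circ(v_3\circ(v_4\circ f))=0.
 \]
Passing to a homogeneous component and linearizing in $x$, we get the same equality with $g$ multilinear and $\bar g\ne0$. By the remark following Proposition \ref{prop:two}, the T-ideal generated by $g$ has the required property.
\end{proof}

For $w\in A(V)$, put $\delta(w)=\frac12(w\otimes1-1\otimes w)\in B(V)$.

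\begin{proposition}\label{prop:eater}
There is an essential T-ideal $T_0$, spanned by the values of one multilinear polynomial $g$, such that
 \[
\pi(L_t)\,\delta(\bar a_1\bar a_2)\,\delta(\bar a_3\bar a_4)\in\pi(U(V))
 \]
for all $V$, all $t\in T_0(V)$ and all $a_1,\ldots,a_4\in J(V)$.
\end{proposition}

\begin{proof}
Let $\bar g_0$ be a nonzero element of Zelmanov's ideal, and put $g=y\circ(y'\circ g_0)$ with new variables $y,y'$. The condition $\bar gabc+cba\bar g\in\SJ(X)$, for three further variables $a,b,c$, is preserved by taking homogeneous components, by linearization, and by substitutions. We may therefore assume that $g_0$ is multilinear. The values of $g$ then span an essential T-ideal $T_0$ whose values in every free special Jordan algebra eat tetrads.

Work in $A(V\oplus\kk z)$, and let $\Pi_r$ be the span of the products of $r$ elements of $\SJ$ at least one of which is a value of $T_0$. We have $\Pi_{r-1}\subset\Pi_r$, and the equality $ab+ba=2a\circ b$ shows that these products are skew-symmetric in their factors modulo $\Pi_{r-1}$. In particular, $\Pi_4$ is spanned by the products that begin with a value of $T_0$, so $H\cap\Pi_4\subset\SJ$. Also, $*$ acts on $\Pi_r/\Pi_{r-1}$ by the sign $(-1)^{r(r-1)/2}$. For $a\in\SJ$ and $v\in\Pi_4$, this gives $av\equiv\frac12a\circ(v+v^*)$ modulo $\Pi_4$, so $\Pi_5\subset\SJ+\Pi_4$ and $H\cap\Pi_5\subset\SJ$. For $r=6$ the sign is $-1$, so $H\cap\Pi_6=H\cap\Pi_5\subset\SJ$. It remains to note that the element in the statement is a symmetric tensor, and corresponds to an element of $H\cap\Pi_6$ under the identification of Section \ref{sec:envelopes}.
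\end{proof}

\section{Multiplication envelopes of free Jordan algebras}

In this section, we shall pass from one special identity to all of them. Throughout, $V$ has finite dimension $D\ge1$, and $J=J(V)$. The algebra $B$ is generated by $\pi(U)$ and antisymmetric tensors, and has a simple presentation in these terms. We first show that the vanishing in $B$ of any element of $K$ can be derived using only $O(D)$ antisymmetric factors at a time. We then remove these factors in pairs by means of Proposition \ref{prop:eater}. Only finitely many special identities obstruct this process, and Proposition \ref{prop:annihilator} takes care of them.

\subsection{A presentation of the tensor square}

Let $\Phi$ be the free associative algebra on two copies of the vector space $J$, with elements denoted by $\ell_a$ and $d_a$. Let $\Phi_r$ be the span of the monomials with at most $r$ factors $d_a$, so that $\Phi_0$ is the free algebra on the symbols $\ell_a$. A monomial is even or odd according to its number of factors $d_a$. Define a homomorphism
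 \[
\ev\colon\Phi\to B,\qquad \ev(\ell_a)=\pi(L_a),\quad\ev(d_a)=\delta(\bar a).
 \]
It sends even elements to symmetric tensors and odd elements to antisymmetric ones. The elements $\lambda_a=\ell_a+d_a$ and $\mu_a=\ell_a-d_a$ are sent to $\bar a\otimes1$ and $1\otimes\bar a$. Since $A(V)$ is the universal associative envelope of $J(V)$, the map $\ev$ is surjective, and its kernel $\fN$ is generated by the span $R\subset\Phi_2$ of the elements
\begin{gather*}
\lambda_1-1,\qquad\mu_1-1,\qquad[\lambda_a,\mu_b],\\
\lambda_a\lambda_b+\lambda_b\lambda_a-2\lambda_{a\circ b},\qquad\mu_a\mu_b+\mu_b\mu_a-2\mu_{a\circ b}.
\end{gather*}
The space $R$ is the sum of its even and odd parts. Put $\fN_r=\sum_{i+j\le r}\Phi_iR\Phi_j$.

\begin{proposition}\label{prop:filling}
We have $\ev(\Phi_D)=B$ and $\Phi_0\cap\fN\subset\fN_{3D+5}$.
\end{proposition}

\begin{proof}
The space $R$ contains $d_1$. It also contains $d_a\ell_b+d_b\ell_a-d_{a\circ b}$, which is half the odd part of $\lambda_a\lambda_b+\lambda_b\lambda_a-2\lambda_{a\circ b}+[\lambda_a,\mu_b]$. By induction on the degree of $a\in J$, it follows that
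\begin{equation}\label{eq:last}
\lambda_a\in\lambda_V\Phi_0+\Phi_0+R\Phi_0.
\end{equation}
Put $W=\sum_{r\le D}\lambda_V^r\Phi_0\subset\Phi_D$. We claim that $\lambda_J^r\Phi_0\subset W+\fN_r$ for all $r$. Modulo $\lambda_J^{r-1}\Phi_0+\fN_r$, a product $\lambda_{a_1}\cdots\lambda_{a_r}u$ with $u\in\Phi_0$ is skew-symmetric in the $a_i$. Moving each factor in turn to the last position and applying \eqref{eq:last}, we may assume that all $a_i$ belong to $V$. Such a product lies in $W$ if $r\le D$, and is congruent to zero if $r>D$. The claim follows by induction on $r$.

For $w\in\lambda_V^r$, we have $\ell_aw=w\ell_a+\frac12[\lambda_a,w]+\frac12[\mu_a,w]$, and the last term belongs to $\fN_r$. Together with the claim, this shows that $\xi W\subset W+\fN_{D+1}$ for every generator $\xi$ of $\Phi$. Choose elements $\xi\star w\in W$, bilinear in $\xi$ and $w\in W$, such that $\xi\star w-\xi w\in\fN_{D+1}$, and such that $\ell_a\star w=\ell_aw$ for $w\in\Phi_0$. As $\Phi$ is free, this makes $W$ a $\Phi$-module. By induction on the length of a monomial,
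\begin{equation}\label{eq:star}
u\star w-uw\in\fN_{D+1+r}\qquad\text{for }u\in\Phi_r,\ w\in W.
\end{equation}
Taking $w=1$, we see that $\ev(W)=B$, and that $\Phi_{D+1}\subset\Phi_D+\fN_m$ for $m=2D+2$. Hence
 \[
\Phi_{m+1}=\Phi_{D+1}\Phi_{m-D}\subset\Phi_m+\Phi_mR\Phi.
 \]
This implies that $(\Phi_mR)\star W$ is a submodule of $W$, so it contains $\fN\star W$. For $k\in\Phi_0\cap\fN$ we conclude, using \eqref{eq:star} once more, that
 \[
k=k\star1\in(\Phi_mR)\star W\subset\Phi_mRW+\fN_{D+m+3}\subset\fN_{3D+5}.\qedhere
 \]
\end{proof}

\subsection{An annihilator of all special identities}

We enlarge the space of odd generators so that the symbols $\ell_a$ can be moved past them. Put $G=J\otimes J$, and write $G^i$ for its tensor powers. Let $F=\bigoplus_{i\ge0}G^i\otimes\Phi_0$ be the smash product of the tensor algebra of $G$ and the algebra $\Phi_0$, with the commutation rule
 \[
[\ell_a,b\otimes c]=(a\circ b)\otimes c-b\otimes(a\circ c).
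 \]
It is graded by $i$. The associative identity $\frac12[a,bc]=(a\circ b)c-b(a\circ c)$ shows that the formulas $\ev(\ell_a)=\pi(L_a)$ and $\ev(b\otimes c)=\delta(\bar b\bar c)$ define a homomorphism $\ev\colon F\to B$. The homomorphism $\Phi\to F$ that fixes $\Phi_0$ and sends $d_a$ to $a\otimes1$ commutes with $\ev$.

The surjection $\Phi_0\to U$ sending $\ell_a$ to $L_a$ gives a left $F$-module
 \[
M=F\otimes_{\Phi_0}U=\bigoplus_{i\ge0}G^i\otimes U,
 \]
and $\ev$ induces a map $M\to B$. The element $\ell_a$ acts on $G^i\otimes U=J^{\otimes2i}\otimes U$ as the sum of the operators $L_a$ on the $2i+1$ factors, taken with alternating signs. Therefore the relations $\ell_1=1$, \eqref{eq:cyclic} and \eqref{eq:derivation} hold on $M$, although \eqref{eq:cubic} need not hold. Let $\calL\subset\Phi_0$ be the span of $1$ and all $\ell_a$, and let $\calC\subset\Phi_0$ be the span of the left-hand sides of \eqref{eq:cubic}.

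The algebra $F$ is defined for any free Jordan algebra $J$, and is functorial in $J$. So we may speak of multilinear elements of the algebra $F$ associated with $J(X)$, and of their values under substitutions $X\to J(V)$.

\begin{definition}
A subspace of $F$, given for every $V$, is \emph{uniform} if it is spanned by the values of finitely many multilinear elements that do not depend on $V$.
\end{definition}

The spaces $G$, $\calL$, $\calC$ and the image of $R$ are uniform, and so are sums and products of uniform subspaces. On $M$, the commutator with $[\ell_a,\ell_b]$ acts on $\ell_c$ and on the elements of $G$ by applying the derivation $\partial_{a,b}$ to their arguments. Thus it preserves the space of operators defined by a uniform subspace $\calS$. Suppose that $M'$ and $M''$ are $\Phi_0$-submodules of $M$ with $\calS M'\subset M''$. Proposition \ref{prop:two} applies to $W=\calS M'+\calC M''$, and $\calC W\subset W$, so
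\begin{equation}\label{eq:closure}
\Phi_0\,\calS M'\subset\calL^2\calS M'+\calL^2\calC M''.
\end{equation}

\begin{theorem}\label{th:annihilator}
There is an essential T-ideal $T$, independent of $V$, such that the ideal $Q=P_T^{16D}$ of $U$ satisfies
 \[
QK=KQ=0,\qquad \pi(Q)\Gamma+\Gamma\pi(Q)\subset\pi(U).
 \]
\end{theorem}

\begin{proof}
Put $E=G^2$, and filter the even parts of $F$ and $M$ by
 \[
F_r=\bigoplus_{i\le r}E^i\otimes\Phi_0,\qquad M_r=\bigoplus_{i\le r}E^i\otimes U.
 \]
Each $M_r$ is a $\Phi_0$-submodule, and $M_0=U$.

\emph{Step 1: the kernel in terms of even relations.} By Proposition \ref{prop:filling}, we have $K\subset\fN_{3D+5}\cdot1$ in $M$. The image of $\Phi_i$ in $F$ lies in $\bigoplus_{p\le i}G^p\otimes\Phi_0$, so \eqref{eq:closure} gives
 \[
K\subset\sum_{i+j\le3D+7}G^i\,\calL^2(R+\calC)\,(G^j\otimes U).
 \]
Let $\calS$ be the even part of $(\kk+G)\calL^2(R+\calC)(\kk+G)$. It is a uniform subspace of $F_2$, and $\ev(\calS)=0$. Taking even parts in the last inclusion, we obtain
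\begin{equation}\label{eq:kernel}
K\subset\sum_{i+j\le2D+4}E^i\calS M_j.
\end{equation}

\emph{Step 2: lowering operators.} Let $T_0$ and $g$ be as in Proposition \ref{prop:eater}. Applying that proposition to distinct variables, we find an element $\eta(\bc;h)\in\Phi_0$, given by one multilinear expression in the arguments $\bc$ of $g$ and the four components of $h\in E$, such that $\ev(\eta(\bc;h))=\ev(\ell_{g(\bc)}h)$. For each $\bc$ and each $r\ge1$, define a linear map $\theta_r^{\bc}\colon M_r\to M_{r-1}$ by
 \[
\theta_r^{\bc}(hm)=\eta(\bc;h)m\quad(h\in E,\ m\in E^{r-1}\otimes U),\qquad
\theta_r^{\bc}(m)=\ell_{g(\bc)}m\quad(m\in M_{r-1}).
 \]
The same formulas, with $\Phi_0$ in place of $U$, define $\theta_r^{\bc}\colon F_r\to F_{r-1}$. In both cases,
\begin{equation}\label{eq:evtheta}
\ev(\theta_r^{\bc}(m))=\pi(L_{g(\bc)})\ev(m).
\end{equation}
Since $\Phi_0$ preserves each summand $E^j\otimes U$, we also have, for $e\ge1$,
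\begin{equation}\label{eq:local}
\theta_{e+j}^{\bc}(\rho m)=\theta_e^{\bc}(\rho)m\qquad(\rho\in F_e,\ m\in E^j\otimes U).
\end{equation}
By Proposition \ref{prop:filling}, $\Gamma=\ev(M_D)$. By \eqref{eq:evtheta}, $\pi(P_{T_0})\ev(M_r)\subset\ev(M_{r-1})$. Hence
\begin{equation}\label{eq:conductor}
\pi(P_{T_0})^D\,\Gamma\subset\pi(U).
\end{equation}

\emph{Step 3: finitely many obstructions.} Let $\calE\subset F_1$ be the span of all elements $\ell_{g(\bc)}h-\eta(\bc;h)$, and define
 \[
\calR_2=\calL^2\calS,\qquad
\calR_1=\calL^2\Bigl(\calE+\calC E+\sum_{\bc}\theta_2^{\bc}(\calR_2)\Bigr),\qquad
\calR_0=\sum_{\bc}\theta_1^{\bc}(\calR_1).
 \]
Each $\calR_e$ is a uniform subspace of $F_e$, and $\ev(\calR_e)=0$ by \eqref{eq:evtheta}. In particular, the image of $\calR_0$ in $U$ is spanned by the values of finitely many multilinear elements of $K(X)$. By Proposition \ref{prop:annihilator}, there is an essential T-ideal $T_1$, independent of $V$, such that $P_{T_1}\calR_0=0$ in $U$.

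Let $Z_r\subset M_r$ be the sum of the spaces $E^i\calR_eM_j$ with $e\in\{1,2\}$ and $i+e+j\le r$. Thus $Z_0=0$, and $K\subset Z_{2D+6}$ by \eqref{eq:kernel}. Since $\calC M_0=0$ and $\calL^2\calC E\subset\calR_1$, we have $\calL^2\calC M_r\subset Z_r$ for all $r$. Each of $\calR_1,\calR_2$ is the product of $\calL^2$ and a uniform subspace, so \eqref{eq:closure} gives
 \[
\Phi_0\calR_eM_j\subset\calR_eM_j+\calL^2\calC M_{e+j}\subset Z_{e+j}.
 \]
As $\Phi_0E^i\subset E^i\Phi_0$, it follows that $Z_r$ is a $\Phi_0$-submodule. All the defining relations of $U$ hold on $M_r/Z_r$, so this quotient is a $U$-module.

\emph{Step 4: descent.} Let $r\ge1$. We claim that $P_{T_1}$ annihilates the image of $\theta_r^{\bc}(Z_r)$ in $M_{r-1}/Z_{r-1}$. It is enough to consider $v=h_1\cdots h_i\,\rho\,m$ with $h_1,\ldots,h_i\in E$, $\rho\in\calR_e$, $m\in E^j\otimes U$ and $i+e+j\le r$. There are three cases.
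\begin{itemize}
\item If $i+e+j<r$, then $v\in Z_{r-1}$, and $\theta_r^{\bc}(v)=\ell_{g(\bc)}v\in Z_{r-1}$.
\item If $i+e+j=r$ and $i>0$, write $v=h_1v'$ with $v'\in Z_{r-1}$, and let $v''$ be the projection of $v'$ to $M_{r-2}$ along $E^{r-1}\otimes U$. Then
 \[
\theta_r^{\bc}(v)=\eta(\bc;h_1)v'+\bigl(\ell_{g(\bc)}h_1-\eta(\bc;h_1)\bigr)v''\in Z_{r-1}+\calE M_{r-2}\subset Z_{r-1}.
 \]
\item If $i=0$ and $e+j=r$, then $\theta_r^{\bc}(v)\in\calR_{e-1}M_j$ by \eqref{eq:local}. For $e=2$, this space lies in $Z_{r-1}$. For $e=1$, its image in the $U$-module $M_{r-1}/Z_{r-1}$ is annihilated by $P_{T_1}$.
\end{itemize}
This proves the claim. On $U=M_0$, the map $\theta_r^{\bc}$ is left multiplication by $L_{g(\bc)}$. Since $U\cap Z_r$ is a left ideal of $U$, and the elements $g(\bc)$ span $T_0(V)$, we get
 \[
P_{T_1}P_{T_0}(U\cap Z_r)\subset U\cap Z_{r-1}.
 \]
Therefore $(P_{T_1}P_{T_0})^{2D+6}K=0$.

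Put $T=T_0\cap T_1$. As $4D+12\le16D$, we have $QK=0$, and $\pi(Q)\Gamma\subset\pi(U)$ by \eqref{eq:conductor}. The anti-involution of $U$ corresponds under $\pi$ to $*\otimes*$, so it preserves $K$; it also preserves $Q$. Applying it gives the other two assertions.
\end{proof}

\subsection{An ideal without special identities}

An annihilator of $K$ does not by itself bound the size of $K$. To get such a bound, we shall find an ideal that intersects $K$ trivially. Let $T$ be as in Theorem \ref{th:annihilator}, and put $P=P_{T^3}$. Let $I$ be the ideal of $A=A(V)$ generated by the image of $T^3(V)$, and put $\fI_n=I^n\otimes A+A\otimes I^n\subset B$.

\begin{theorem}\label{th:intersection}
We have $K\cap P^{256D}=0$ and $\Gamma\cap\fI_{16D}\subset\pi(U)$.
\end{theorem}

\begin{proof}
For $t\in T(V)$, we have
 \[
\bar t^{\,2}\otimes1=2\pi(L_t)(\bar t\otimes1)-\pi(2L_t^2-L_{t\circ t})\in\pi(P_T)B,
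 \]
and similarly for $1\otimes\bar t^{\,2}$. The ideal $T^3(V)$ is contained in the span of the squares of elements of $T(V)$. Its image generates $I$ already as a right ideal, because $x\bar t=2x\circ\bar t-\bar tx$ for $x\in V$. Thus $\fI_1\subset\pi(P_T)B$. Since $\fI_1$ is a two-sided ideal, induction on $n$ and symmetry give
\begin{equation}\label{eq:ideals}
\fI_n\subset\fI_1^n\subset\pi(P_T)^nB\cap B\pi(P_T)^n.
\end{equation}
Let $w\mapsto w^+$ be the symmetrization $B\to\Gamma$, which is a map of $\Gamma$-bimodules. Applying it to \eqref{eq:ideals} for $n=16D$, we find $\Gamma\cap\fI_{16D}\subset\pi(Q)\Gamma\subset\pi(U)$. This is the second assertion.

Since $QK=KQ=0$, there are well-defined products $q\cdot w$ and $w\cdot q$ in $U$ for $q\in Q$ and $w\in\pi(U)$, computed with any preimage of $w$. Put $m=32D$. By \eqref{eq:ideals}, any elements $v,w\in\fI_m$ can be written as
 \[
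v=\sum_i\pi(q_i)v_i,\qquad w=\sum_jw_j\pi(q_j'),
 \]
with $q_i,q_j'\in Q$, $v_i\in\pi(Q)B$ and $w_j\in B\pi(Q)$. We define
 \[
\beta(v,w)=\sum_iq_i\cdot(v_iw)^+=\sum_{i,j}q_i\cdot(v_iw_j)^+\cdot q_j'=\sum_j(vw_j)^+\cdot q_j'.
 \]
All the symmetrized elements here belong to $\pi(U)$ by Theorem \ref{th:annihilator}. The first expression does not depend on the decomposition of $w$, and the last does not depend on that of $v$, so $\beta$ is well defined. The first expression also shows that $\beta(vb,w)=\beta(v,bw)$ for $b\in B$. We obtain a linear map $\beta\colon\fI_m\otimes_B\fI_m\to U$.

We have $\pi(P)\subset\fI_1$, so $\pi(P^{4m})\subset\fI_1^{4m}\subset\fI_{2m}$. Moreover, $P^{4m}\subset Q^2$. Writing $u\in P^{4m}$ as a sum of products of two elements of $Q$, we see that
\begin{equation}\label{eq:beta}
\beta(\pi(u),\pi(u'))=uu'\qquad\text{for }u,u'\in P^{4m}.
\end{equation}

The kernel of the multiplication map $\fI_n\otimes_B\fI_n\to B$ is $\Tor_2^B(B/\fI_n,B/\fI_n)$. Now $B/\fI_n=A/I^n\otimes A/I^n$, and the free algebra $A$ has global dimension one. The K\"unneth formula therefore identifies this kernel, compatibly with the inclusions of ideals, with
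 \[
\Tor_1^A(A/I^n,A/I^n)^{\otimes2}=(I^n/I^{2n})^{\otimes2}.
 \]
The natural map $I^{2m}/I^{4m}\to I^m/I^{2m}$ is zero. Hence the kernel for $n=2m$ is sent to zero in $\fI_m\otimes_B\fI_m$.

Let $k=\sum_iu_iu_i'\in K$ with $u_i,u_i'\in P^{4m}$. The tensor $\sum_i\pi(u_i)\otimes\pi(u_i')$ belongs to the kernel for $n=2m$, so it vanishes in $\fI_m\otimes_B\fI_m$. By \eqref{eq:beta}, $k=0$. Since $8m=256D$, the first assertion follows.
\end{proof}

\section{Free Jordan algebras}

In this section, we shall combine Theorem \ref{th:intersection} with Corollary \ref{cor:powers} to prove the main theorem, and then return to Lie algebras in $\TKK$.

\subsection{Dimensions and structure}

We keep the notation $T$, $P$, $I$, $\fI_n$. Since $T$ does not depend on $V$, the ideals $P$, $I$ and $\fI_n$ are functorial in $V$.

\begin{proof}[Proof of the main theorem]
Composing $\pi$ with the augmentation of the second factor of $B$ gives a surjection $U\to A$ that sends $P$ into $I$. Thus $B/\fI_N$ is a quotient of $(U/P^N)^{\otimes2}$ for every $N$.

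(i) By Theorem \ref{th:intersection}, $K$ embeds into $U/P^{256D}$, and $\Gamma/\pi(U)$ is a subquotient of $B/\fI_{16D}$. As $T^3$ is essential, both have polynomial growth by Corollary \ref{cor:powers}. By \eqref{eq:Euler}, so do $S(V)$ and $H(V)/\SJ(V)$. There are $D^{\lceil n/2\rceil}$ palindromes of length $n$, so $\dim H(V)_n=\frac12(D^n+D^{\lceil n/2\rceil})$.

(ii) Fix an integer $D\ge1$. By Theorem \ref{th:intersection}, the functors
 \[
K\cap P^{256D}\qquad\text{and}\qquad(\Gamma\cap\fI_{16D})/(\pi(U)\cap\fI_{16D})
 \]
vanish on $\kk^D$. By Schur--Weyl duality, their multilinear components contain only irreducible modules whose diagrams have more than $D$ rows. The $\mathfrak{S}_n$-modules $U(n)$ and $B(n)$ are quotients of the sum of $2^n$ copies of the regular representation. By the Robinson--Schensted correspondence, the isotypic components of the regular representation with more than $D$ rows have total dimension equal to the number of permutations with a decreasing subsequence of length $D+1$. This number is at most $\binom nDn!/D!\le2^nn!/D!$.

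Let $\zeta>0$, and let $C$ be the constant of Corollary \ref{cor:powers} for $T^3$ and $\zeta$. The estimates above show that, for all $n$ and $D$,
 \[
\frac{\dim K(n)}{n!}\le\frac{C^{256D}}{\zeta^n}+\frac{4^n}{D!},\qquad
\frac{\dim(\Gamma/\pi(U))(n)}{n!}\le\frac{C^{32D}}{\zeta^n}+\frac{4^n}{D!}.
 \]
Take $D=\lceil n/\sqrt{\log n}\,\rceil$. Then $D/n\to0$ and $(D!)^{1/n}\to\infty$, so the $n$-th roots of both right-hand sides tend to $1/\zeta$. As $\zeta$ is arbitrary, the assertion follows from \eqref{eq:shift} and from the equality $\dim H(n)=n!/2$ for $n\ge2$.

(iii) Define essential T-ideals by $T^{[0]}=T^3$ and $T^{[i+1]}=(T^{[i]})^3$. By \eqref{eq:cubic} and induction on $i$, we have $L_t\in P^{2^i}$ for all $t\in T^{[i]}(V)$. By the Leibniz rule, the derivatives of an element of $T^{[i+1]}(V)\subset T^{[i]}(V)\circ T^{[i]}(V)$ belong to $P^{2^i}$. Choose $i$ with $2^i\ge256D$. The derivatives of an element of $S(V)\cap T^{[i+1]}(V)$ then lie in $K\cap P^{256D}=0$, so that element is zero by \eqref{eq:Euler}. Hence the map
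 \[
J(V)\to\SJ(V)\times J(V)/T^{[i+1]}(V)
 \]
is injective, and its restriction to $\Jord(V)$ gives the required subdirect product.
\end{proof}

The conjecture of \cite{KM} also predicted the decomposition of $\Jord(n)$ into irreducible modules. For a partition $\lambda$ of $n$, let $\chi_\lambda$ be the corresponding irreducible character of $\mathfrak{S}_n$, let $d_\lambda$ be its degree, and let $m_\lambda$ be its multiplicity in $\Jord(n)$. Let $w_0\in\mathfrak{S}_n$ be the order-reversing permutation.

\begin{corollary}
For every $\varepsilon>0$, we have
 \[
\sum_{\lambda\vdash n}d_\lambda\left|m_\lambda-\frac{d_\lambda+\chi_\lambda(w_0)}{2}\right|=O(\varepsilon^nn!).
 \]
\end{corollary}

\begin{proof}
The module $H(n)$ is the space of invariants of right multiplication by $w_0$ in $\kk\mathfrak{S}_n$, so its multiplicities are $\frac12(d_\lambda+\chi_\lambda(w_0))$. The sum is therefore at most $\dim S(n)+\dim(H/\SJ)(n)$.
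\end{proof}

\subsection{Free Lie algebras: the Poincar\'e--Birkhoff--Witt map}

Let $L(2)$ be the adjoint $\mathfrak{sl}_2$-module. As in \cite{DK}, we write $\Lie^{\TKK}$ and $\Ass^{\TKK}$ for the free Lie and the free associative algebras in $\TKK$. The next result shows that passing from the former to the latter loses very little.

\begin{corollary}
The kernel of the canonical map
 \[
\Lie^{\TKK}(L(2)\otimes V)\to\Ass^{\TKK}(L(2)\otimes V)
 \]
has polynomial growth if $\dim V$ is finite. Its multilinear component of degree $n$ has dimension $O(\varepsilon^nn!)$ for every $\varepsilon>0$.
\end{corollary}

\begin{proof}
For a non-unital Jordan algebra $\calJ$, the Tits--Allison--Gao construction is $\TAG(\calJ)=\calB(\calJ)\oplus L(2)\otimes\calJ$, where $\calB(\calJ)$ is the quotient of $\Lambda^2(\calJ)$ by the relations
 \[
c\wedge(a\circ b)=(c\circ a)\wedge b+(c\circ b)\wedge a.
 \]
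The source of our map is $\TAG(\Jord(V))$ by \cite{KM}, and its image is $\TAG(\SJord(V))$ by \cite[Th.~5.2]{DK}; both identifications respect the generators. So the kernel is the sum of $L(2)\otimes S(V)$ and the image of $S(V)\wedge\Jord(V)$ in $\calB(\Jord(V))$. By the displayed relation, the second summand is a quotient of $S(V)\otimes V$, and the main theorem applies.
\end{proof}

\subsection{Further observations}

\subsubsection{A gap in the growth of varieties}

For a variety of non-unital Jordan algebras, let $c_n$ be the dimension of the multilinear component of degree $n$ of its free algebra. There are just two possibilities: either $c_n=n!\,(\frac12+O(\varepsilon^n))$ for all $\varepsilon>0$, or $c_n=O(\varepsilon^nn!)$ for all $\varepsilon>0$. If the variety contains all special algebras, then $\dim\SJord(n)\le c_n\le\dim\Jord(n)$, and the main theorem gives the first estimate. Otherwise it satisfies a multilinear identity outside $S(X)$. Replacing the variables of this identity by associators in disjoint sets of variables, we obtain an identity outside $S(X)$ that remains true after adjoining a unit. If $T'$ is the T-ideal that it generates, then $c_{n+1}\le\dim(U/P_{T'})(n)$, and Proposition \ref{prop:entire} gives the second estimate.

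\subsubsection{The error terms}

The T-ideal of Theorem \ref{th:annihilator} comes from a comparison of dimensions, and our proof gives no reasonable value for the exponent $c(D)$. We do not know its optimal value, nor whether the Hilbert series of $\Jord(V)$ is rational for $D\ge3$. By (iii), the ideal of special identities in $D$ variables embeds as an ideal into a finitely generated relatively free Jordan PI-algebra, so both questions can now be approached by the methods of PI theory.

\end{document}
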